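\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\def\bC{{\mathbb C}}
\def\bR{{\mathbb R}}
\def\bP{{\mathbb P}}
\def\bN{{\mathbb N}}
\def\bQ{{\mathbb Q}}
\def\cF{{\mathcal F}}
\def\cL{{\mathcal L}}
\def\cO{{\mathcal O}}
\def\cA{{\mathcal A}}
\def\cR{{\mathcal R}}
\def\fm{{\mathfrak m}}
\def\fp{{\mathfrak p}}
\def\fa{{\mathfrak a}}
\def\hW{{\widehat W}}
\DeclareMathOperator{\NAmp}{NAmp}
\DeclareMathOperator{\Sep}{Sep}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\newtheorem*{thma}{Theorem A}
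\newtheorem*{corb}{Corollary B}

\begin{document}

\title[Mappings tangent to singular foliations]{Degeneracy of holomorphic mappings tangent to singular foliations of codimension one}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Foliations; tautological inequalities; algebraic degeneracy; Green--Griffiths--Lang conjecture}
\subjclass[2020]{32H25, 32H30, 32S65}

\begin{abstract}
Let $X$ be a projective manifold of general type of dimension $n$. We prove that the mappings $\bC^{n-1}\to X$ of generic maximal rank tangent to a given codimension one foliation lie in a single proper algebraic subset. Nothing is assumed on $n$ or on the singularities of the foliation. If the cotangent bundle of $X$ is big, the same conclusion follows for all mappings $\bC^{n-1}\to X$ of generic maximal rank.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Green--Griffiths--Lang conjecture predicts that the entire curves on a manifold of general type lie in a proper algebraic subset. Foliations entered this subject with Bogomolov \cite{Bo}, who used symmetric differentials to turn the rational and elliptic curves on a surface of general type with $c_1^2>c_2$ into leaves. Transcendental leaves were treated by McQuillan \cite{McQ}; see also \cite{Br}.

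\begin{theorem}[McQuillan]
An entire curve tangent to a foliation on a surface of general type is not Zariski dense.
\end{theorem}

No condition on the singularities appears here. This matters in applications, since one has no control on the foliations produced by symmetric differentials. Very recently Guo, Hou and Xie \cite{GHX} proved the conjecture for all surfaces. In higher dimension it is open; see \cite{De} for results on foliations by curves under hypotheses on the singularities.

Gasbarri, Pacienza and Rousseau studied mappings which parametrize leaves of higher dimension. Write $\NAmp$ for the non-ample locus. For singular foliations on manifolds of general type their result is the following \cite[Theorem C]{GPR}.

\begin{theorem}[Gasbarri--Pacienza--Rousseau]
Let $\cF$ be a codimension one foliation on a projective manifold $X$ of general type of dimension $n$. Assume that its singularities are canonical and admit local holomorphic first integrals. Then $\NAmp(K_X)$ contains the image of every $f:\bC^{n-1}\to X$ of generic maximal rank tangent to $\cF$.
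\end{theorem}

They ask whether the first integrals can be dispensed with, and observe that this would give degeneracy for arbitrary singularities when $n=3$. We obtain degeneracy without either hypothesis, in every dimension.

\begin{thma}
Let $X$ be a projective manifold of general type of dimension $n\geq2$, and let $\cF$ be a codimension one foliation on $X$ with arbitrary singularities. There is a proper algebraic subset of $X$ containing the image of every meromorphic mapping $f:\bC^{n-1}\dashrightarrow X$ of generic maximal rank tangent to $\cF$. The same holds for a non-integrable distribution of codimension one.
\end{thma}

Because the singularities are arbitrary, we can deduce a statement in which no foliation is given. It extends to every dimension McQuillan's theorem on surfaces with $c_1^2>c_2$.

\begin{corb}
Let $X$ be a projective manifold of dimension $n\geq 2$ with big cotangent bundle, that is, $H^0(X,S^m\Omega_X^1\otimes A^{-1})\neq0$ for some $m$ and some ample $A$. There is a proper algebraic subset of $X$ containing the image of every holomorphic mapping $\bC^{n-1}\to X$ of generic maximal rank.
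\end{corb}

The exceptional set in Theorem A cannot be taken to be $\NAmp(K_X)$, even for canonical singularities.

\begin{example}
Let $C$ be a line on the Fermat quintic surface $X$. For $m\gg0$, a very general section of $T_X(-\log C)(m)$ defines a foliation whose singular points are nondegenerate with non-rational ratio of eigenvalues, hence canonical. The line $C$ is invariant, whereas $\NAmp(K_X)=\emptyset$.
\end{example}

We now describe the proof. It takes place on a birational model $Y$ with simple singularities, studied in Section 2. There $K_Y+D=K_\cF+\cL$, where $D$ is the union of the invariant algebraic hypersurfaces and $\cL$ is the logarithmic conormal bundle. The difficulty comes from the transcendental, possibly divergent, separatrices. As in \cite{GPR}, we use sections vanishing to high order along them. We also show that regular and irregular singularities never occur on the same one.

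In Section 3 we replace Ahlfors currents by limits of potentials on the plane, following the method of Eremenko and Sodin \cite{ES}. Since $K_\cF$ is pseudoeffective \cite{CP}, the tautological inequality becomes an equality, and this bounds the proximity to any divisor by the proximity to $D$. In Section 4 we estimate the curvature of $\cL$ by means of the Bott connection, as in \cite{Br,GPR}, but with a correction near the irregular separatrices. A Liouville argument finishes the proof in Section 5.

Simple models are due to Seidenberg \cite{Sei} for $n=2$ and to Cano \cite{Can} for $n=3$. In higher dimension, local uniformization along rational valuations of rank one is proved in \cite{Fe,CF}. Lacking a published reference for the global statement, we prove the form that we need in Section 6. The use of transcendence defect and shrinking discs there is modelled on \cite{Ke}.

Two natural extensions are not settled here.

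\begin{question}
Does Corollary B hold for every manifold of general type of dimension $n\geq3$?
\end{question}

\begin{question}
Does Theorem A hold for singular foliations of rank $p<n-1$ and mappings from $\bC^p$?
\end{question}

\section{Simple singularities}

We put $d^c=i(\bar\partial-\partial)$, so that $dd^c$ is the Laplacian on $\bC$. The curvature of a hermitian line bundle with local frame $e$ is $\Theta=-dd^c\log\|e\|$.

\subsection{Local models}

\begin{lemma}\label{closed}
Let $\beta$ be a meromorphic (resp.\ rational) $1$-form with poles on $x_1\cdots x_r=0$. If $d\beta$ is logarithmic, then locally $\beta=dh+\beta'$, where $h$ is meromorphic (resp.\ rational) with poles on the same divisor and $\beta'$ is logarithmic. If $d\beta$ is holomorphic, the residues of $\beta'$ are constant.
\end{lemma}

\begin{proof}
Suppose that $\beta$, written in the logarithmic frame, has a pole of order $k\geq1$ along $x_1=0$. Put $\xi=x_1\partial_{x_1}$. By Cartan's formula, $\beta+\frac1k d(\beta(\xi))$ differs from $\beta+\frac1k\Lie_\xi\beta$ by a logarithmic form. Its order is therefore smaller along $x_1=0$, and no larger along the other components. We conclude by induction. The last assertion follows by taking residues of $d\beta'$.
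\end{proof}

\begin{definition}
A germ of codimension one foliation is \emph{simple} if, in formal coordinates $y$, it is defined by
\begin{equation}\label{normal}
\Omega=d(y^{-a})+\sum_{i=1}^r\lambda_i\frac{dy_i}{y_i},\qquad r\geq1,\quad a\in\bN^r,\quad\lambda\in\bC^r,
\end{equation}
where
\begin{equation}\label{nonres}
(m\cdot a,\,m\cdot\lambda)\neq(0,0)\quad\text{for all } m\in\bN^r\setminus\{0\}.
\end{equation}
We put $\Sep=\{y_1\cdots y_r=0\}$.
\end{definition}

Nonsingular germs are simple. The form $y^a\Omega$ is logarithmic along $\Sep$, and its residues do not all vanish at $0$. Hence the tangent sheaf $T_\cF$ is formally a subbundle of $T(-\log\Sep)$. The following facts are classical \cite{CC,Can}; we recall the proofs.

\begin{lemma}\label{simple}
\begin{enumerate}
\item A formal arc through $0$ is tangent to a simple germ if and only if it lies in $\Sep$.
\item The pull-back of a simple germ by a germ of mapping $g$ is simple if $g^{-1}(\Sep)$ is a formal normal crossing divisor.
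\item Let $\theta$ be an integrable formal $1$-form, logarithmic along $x_1\cdots x_r=0$, whose residues $b_i$ do not all vanish at $0$. Then $\theta$ is a unit times $y^a\Omega$, with $\Omega$ as in \eqref{normal} and $y_i/x_i$ a unit for $i\leq r$. Condition \eqref{nonres} means that, for every $m\in\bN^r\setminus\{0\}$, the function $\sum m_ib_i$ is not identically zero on $\bigcap_{m_i>0}\{x_i=0\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The components of $\Sep$ are invariant. On an arc not contained in $\Sep$, the form $\Omega$ has a pole by \eqref{nonres}.

(2) The pull-back has the form $d(ux^{-a'})+\sum\lambda_j'\,d\log x_j+d\phi$, with $u$ a unit and $\phi$ regular, and $(a',\lambda')$ satisfies \eqref{nonres}. By the implicit function theorem we remove $u$ and $\phi$ by multiplying one coordinate by a unit.

(3) Straightening nonsingular logarithmic vector fields in $\ker\theta$, we may assume $n=r$. Put $\theta_0=\sum b_i(0)\,d\log x_i$. Among the terms $x^q\eta$ of $\theta$ with $q$ not proportional to $b(0)$, take one of lowest degree. Integrability gives $\theta_0\wedge d\log x^q\wedge\eta=0$. So this term is a combination of $x^q\theta_0$ and $dx^q$, and we remove it by multiplying $\theta$ and one $x_i$ by units.

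In the limit, either $\theta=\theta_0$ or $\theta=u(t)\,d\log t+\psi(t)$. Here $t$ is a monomial, $u$ is a unit, $\psi(0)=0$, and $\psi$ takes values in a complement of $d\log t$ among the constant logarithmic forms. Integrability gives $\psi\wedge\psi'=0$, so $\psi=\psi_0(t)\eta$. Dividing by $\psi_0$, or by $u$ if $\psi=0$, we get a closed form, which we normalize as in (2). Finally, $b_i=-a_i+\lambda_iy^a$ on $x_i=0$ up to a common unit, which proves the last assertion.
\end{proof}

\subsection{Simple models}

\begin{definition}
A \emph{simple model} of $(X,\cF)$ is a birational morphism $Y\to X$ from a projective manifold, with a simple normal crossing divisor $D=\sum D_i$ and a smooth divisor $\hW$ of the formal completion of $Y$ along $D$, having no component in $D$. We require that $\cF$ is nonsingular on $Y\setminus D$, and simple with $\Sep=D\cup\hW$ at every point of $D$.
\end{definition}

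\begin{theorem}\label{reduction}
Every codimension one foliation on a projective manifold has a simple model.
\end{theorem}

This is proved in Section 6, independently of Sections 3--5. For now we fix a simple model and assume that $\cF$ has no rational first integral. By Jouanolou's theorem \cite{Jou} there are finitely many invariant algebraic hypersurfaces. Those not in $D$ are smooth and disjoint, and coincide along $D$ with components of $\hW$. We add them to $D$ and remove these components from $\hW$. Thus \emph{$D$ contains every invariant algebraic hypersurface, and no germ of $\hW$ lies in an algebraic hypersurface}.

Put $\cL=N_\cF^*(D)$, so that $K_Y+D=K_\cF+\cL$. Let $S=\hW\cap D$, with irreducible components $S_j$, and let $I_k=I_{\hW}+I_D^k$. This is a coherent ideal on $Y$ with zero set $S$. Fix an ample $\bQ$-divisor $H$ with positive curvature form $\omega$. The next lemma is the dimension count of \cite[\S4.2]{GPR}.

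\begin{lemma}\label{siegel}
For every $\varepsilon>0$ there are arbitrarily large $m,k$ with $m\leq\varepsilon k$ and a nonzero section $s\in H^0(Y,I_k(mH))$.
\end{lemma}

\begin{proof}
Fix the ratio $k/m$. The number of conditions is at most $\sum_{j<k}h^0(S,mH-jD)=O(m^{n-1})$, while $h^0(Y,mH)$ grows like $m^n$.
\end{proof}

The forms $y^a\Omega$ generate $\cL(\hW)$. Their residue along $\hW$ vanishes on a divisor $\Gamma=\sum a_jS_j$ of $\hW$. At a point of $\Gamma$, the equation of $\hW$ does not occur in $y^a$, and $\Gamma=\{y^a=0\}$. Call a connected component of $\hW$ \emph{regular} if all its $a_j$ are zero, and \emph{irregular} if they are all positive.

\begin{lemma}\label{dichotomy}
Every connected component of $\hW$ is regular or irregular.
\end{lemma}

\begin{proof}
We may assume $n\geq3$. The residue along $\hW$ gives $\cL(\hW)|_{\hW}\simeq\cO(-\Gamma)$. If $a_j>0$, the residue along the component of $D$ containing $S_j$ is a unit at every point of $S_j$. Hence $\cO(\Gamma)|_{S_j}$ is trivial.

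Take $s$ as in Lemma \ref{siegel}, and let $k_l\geq k$ be the finite order of $s|_{\hW}$ along $S_l$. The restriction of $mH-\sum k_lS_l$ to each $S_j$ is effective. Taking degrees and summing with weights $a_j$, we get
$$\sum_l k_l\,(\Gamma\cdot S_l\cdot H^{n-3})\leq m\,(\Gamma\cdot H^{n-2}).$$
On the left, the terms with $a_l>0$ vanish and the others are nonnegative. If some $S_l$ with $a_l=0$ met $\Gamma$, the ratio $k/m$ would be bounded, contrary to Lemma \ref{siegel}.
\end{proof}

Accordingly we write $S=S'\sqcup S''$ and $I_k=I_k'I_k''$, where a prime refers to the regular components and a double prime to the irregular ones.

\subsection{Metrics and the Bott connection}

For an ideal $I$, choose sections $s_l$ generating an ample twist of $I$, with $|I|^2:=\sum\|s_l\|^2\leq1$. Then $dd^c(-\log|I|)\leq C\omega$. Put
$$\rho_i=-\log|I_{D_i}|,\qquad\rho=\sum\rho_i,\qquad\sigma_j=-\log|I_{S_j}|,$$
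$$Z_k'=-\log|I_k'|,\qquad Z_k''=-\log|I_k''|,\qquad Z_k=Z_k'+Z_k''.$$
For $N\geq k$ we have $Z_k=\min(Z_N,k\rho)+O(1)$.

Smooth metrics on $T_Y$, $T_Y(-\log D)$ and $T_\cF$ give three norms $|\cdot|\lesssim|\cdot|_D\lesssim|\cdot|_\cF$ on vectors tangent to the leaves in $Y\setminus D$. Note that $|\cdot|_D$ is comparable to $|\cdot|+\sum|\partial\rho_i|$. All estimates of forms below concern their restrictions to the leaves.

If $\theta$ is a local generator of $\cL$, then $d\theta=\beta\wedge\theta$, and $\beta$ is well defined and closed on the leaves. The real form
$$B=\im\beta-d^c\log\|\theta\|$$
does not depend on $\theta$, and $dB=\Theta_\cL$ on the leaves.

\begin{lemma}\label{local}
\begin{enumerate}
\item We have $|B|\lesssim|\cdot|_\cF\lesssim e^{C\rho}|\cdot|$. Outside any neighbourhood of $S''$ we have $|\cdot|_\cF\lesssim|\cdot|_D$.
\item There is $C_k$ such that $|\cdot|_\cF\lesssim|\cdot|_D+|\partial Z_k|$ where $Z_k\leq k\rho-C_k$.
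\item Along a sequence converging to a point of $D$ with $Z_k-k\rho\to-\infty$, we have $B+d^cZ_k=O(|\cdot|)+o(|\cdot|_\cF)$.
\end{enumerate}
\end{lemma}

\begin{proof}
At a point of $S$, choose coordinates with $D=\{x=0\}$, $x=x_1\cdots x_r$, and $I_k=(z,x^k)$. Then $\hW$ has an equation $\hat z=z-\hat\zeta$, where $\hat\zeta$ is independent of $z$ and divisible by $x^k$. At a point of $D\setminus S$ put $z=\hat z=1$.

We have $\theta=\hat u\hat z\,y^a\Omega$ with $\hat u$ a unit, so $\beta=d\log(\hat u\hat zy^a)$. Thus $\beta$ is a holomorphic section of $T_\cF^*$. Moreover $T_\cF$ is a subbundle of $T_Y$ outside $D$, and of $T_Y(-\log D)$ outside $S''$. This proves (1).

On the leaves $dz=z\alpha+x^k\alpha'$, where $\alpha,\alpha'$ are holomorphic sections of $T_\cF^*$ and $\alpha=d\log\hat z$ at the origin. Also $Z_k+\log|z|$ is a smooth function of the coordinates and of $x^k/z$. Hence, where $x^k/z$ is small,
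$$-2\,\partial Z_k=\alpha+O(|\cdot|)+O(|x^k/z|\,|\cdot|_\cF).$$
Since $\alpha$ and $\Omega_Y^1(\log D)$ generate $T_\cF^*$, we get (2). Finally $d\log y^a=y^a\sum\lambda_i\,d\log y_i$ on the leaves, so this section of $T_\cF^*$ vanishes at the origin. Thus $\beta-\alpha$ agrees at the origin with a holomorphic form on $Y$, which gives (3).
\end{proof}

\section{Tautological inequalities and limit potentials}

In Sections 3, 4 and 5.1 we assume that $Y$ is of general type and that $f:\bC^p\dashrightarrow Y$, with $p=n-1$, is a Zariski dense meromorphic mapping of generic maximal rank tangent to $\cF$. We place the origin of $\bC^p$ at a very general point.

\subsection{Choice of radii}

Let $\langle\phi\rangle_\ell$ be the mean of a function $\phi$ on the sphere of radius $e^\ell$. Let $T(\ell)$ and $N_D(\ell)$ be the characteristic function of $f$ with respect to $\omega$ and the counting function of $D$ at that radius, normalized to vanish at $\ell=-\infty$. Both are convex and nondecreasing. Since $f$ is not rational, $T(\ell)/\ell\to\infty$.

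We use a form of P\'olya peaks. For an integer $\nu\geq1$, let $\ell_\nu$ maximize $(R-\ell)^\nu T(\ell)$ on $\ell\leq R$. For $R$ large, $\ell_\nu\geq\nu$ and the maximum is at least $1$. With $\eta_\nu=(R-\ell_\nu)/\nu$ and $T_\nu=T(\ell_\nu)$ we get
\begin{equation}\label{peak}
T(\ell_\nu+\eta_\nu t)\leq(1-t/\nu)^{-\nu}\,T_\nu\quad(t<\nu),\qquad\log^+(1/\eta_\nu)=o(T_\nu).
\end{equation}
In particular $\ell_\nu+\eta_\nu=o(T_\nu)$. Call a function $\phi$ on $\bC^p$ \emph{negligible} if $\langle|\phi|\rangle_{\ell_\nu+\eta_\nu t}=o(T_\nu)$, locally uniformly in $t\in\bR$.

For a meromorphic function $g$ on $\bC^p$, holomorphic and nonzero at $0$, the lemma on logarithmic derivatives \cite{Vi,Li} states that for $1\leq r<R$
$$\langle\log^+|dg/g|\rangle_{\log r}\leq C_g\Big(1+\log^+T_g(R)+\log R+\log^+\frac1{R-r}\Big),$$
where $T_g$ is the Nevanlinna characteristic. By \eqref{peak}, $\log^+|d\log(g\circ f)|$ is therefore negligible for each of the countably many rational functions $g$ on $Y$ used below.

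\subsection{Equality in the tautological inequality}

Let $J=\partial_1f\wedge\dots\wedge\partial_pf$. It is a meromorphic section of $f^*K_\cF^{-1}$, whose polar divisor is at most $Cf^*D$.

\begin{proposition}\label{taut}
\begin{enumerate}
\item $N_D(\ell)=o(T(\ell))$.
\item The functions $\log^+\|df\|_\cF$ and $\log\|J\|$ are negligible.
\item For every nonzero section $s$ of a line bundle there is $C_s$ such that $(-\log\|s\|-C_s\rho)^+\circ f$ is negligible.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $s$ as in Lemma \ref{siegel}. By Lemma \ref{simple}(1), a general arc transverse to $f^{-1}(D)$ is mapped into $\hW$. So the divisor of $s\circ f$ is at least $kf^*D$. Also $-\log\|s\|\geq Z_k-O(1)$. The First Main Theorem gives
\begin{equation}\label{fmt}
N_D(\ell)+\langle Z_k\circ f/k\rangle_\ell\leq\varepsilon T(\ell)+O(1),
\end{equation}
which proves (1).

The quantities $|\cdot|_D$ and $|\partial Z_k|$ are bounded by a multiple of a finite sum of terms $|dg/g|$ with $g$ rational. Apply Lemma \ref{local}(2) where $Z_k\leq k\rho-C_k$, and Lemma \ref{local}(1) elsewhere. We find that $\log^+\|df\|_\cF$ is at most a negligible function plus $CZ_k\circ f/k$, with $C$ independent of $k$. By \eqref{fmt} it is negligible, and so is $\log^+\|J\|$.

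By the theorem of Campana and P\u aun \cite{CP}, if $K_Y$ is pseudoeffective then so is the determinant of every torsion free quotient of $\Omega_Y^1$. Thus $K_\cF$ is pseudoeffective, and its characteristic function along the Zariski dense mapping $f$ is at least $-o(T)$. Jensen's formula and (1) give $\langle\log\|J\|\rangle_\ell\geq-o(T(\ell))-O(1)$. This proves (2).

Let $\fa_0$ be the ideal of $s$ and $\fa_{i+1}=\fa_i+T_\cF(\fa_i)$. This sequence stabilizes at an invariant ideal. Its zero set lies in $D$, for otherwise it would contain an invariant algebraic hypersurface not in $D$. So $-\log|\fa_i|\leq C\rho+O(1)$ for large $i$. If $g$ is a local generator of $\fa_i$ and $\xi$ is a local section of $T_\cF$, Cramer's rule gives, along $f$,
$$|\xi g|\leq C\,|g|\,|d\log(g\circ f)|\,\|df\|_\cF^{p-1}\,\|J\|^{-1}.$$
Hence $\log^+(|\fa_{i+1}|/|\fa_i|)\circ f$ is negligible for every $i$, and (3) follows.
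\end{proof}

\subsection{Passing to the limit}

For a unit vector $a\in\bC^p$, consider the curve $w\mapsto e^{\ell_\nu+\eta_\nu w}a$, with $w\in\bC$, and let $\gamma_{\nu,a}$ be its composition with $f$. For almost every $a$ the curve avoids the indeterminacy set of $f$.

\begin{lemma}\label{select}
Fix finitely many negligible functions. After passing to a subsequence, there are curves $\gamma_\nu=\gamma_{\nu,a_\nu}$ and numbers $A_\nu\geq T_\nu$ such that:
\begin{enumerate}
\item $\gamma_\nu^*\omega/A_\nu$ converges to a nonzero locally finite measure $\mu$ on $\bC$;
\item $\rho\circ\gamma_\nu/A_\nu$ is bounded in $L^1_{\rm loc}$, and the measures $\gamma_\nu^*D/A_\nu$ tend to $0$;
\item the given functions, restricted to these curves and divided by $A_\nu$, tend to $0$ in $L^1_{\rm loc}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{peak} we may assume that $T(\ell_\nu+\eta_\nu t)/T_\nu$ converges to a convex function of $t$. The limit lies between $0$ and $e^t$ and equals $1$ at $0$, so it is not affine. The mean over $a$ of $\gamma_{\nu,a}^*\omega$ is the Laplacian of $T(\ell_\nu+\eta_\nu\re w)$. The analogous formula holds for $2\pi\gamma_{\nu,a}^*D$ and $N_D$. So we can exhaust $\bC$ by closed squares $Q_j$ such that the mean area of $\gamma_{\nu,a}$ on $Q_1$ exceeds $2cT_\nu$, for some $c>0$.

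Let $\Phi_j(a)$ be the sum of three terms. The first is the area on $Q_j$, and the second is $\int_{Q_j}\rho\circ\gamma_{\nu,a}$. The third is $\delta_{j,\nu}^{-1}$ times the sum of the mass of $\gamma_{\nu,a}^*D$ and the $L^1$ norms of the given functions on $Q_j$. If $\delta_{j,\nu}\to0$ slowly enough as $\nu\to\infty$, the mean of $\Phi_j$ is at most $C_jT_\nu$. Then $\Phi=T_\nu+\sum2^{-j}\Phi_j/C_j$ has mean at most $2T_\nu$. On a set of $a$ of positive measure, the area on $Q_1$ is thus at least $c\,\Phi(a)$. Take $a_\nu$ general in this set, and put $A_\nu=\Phi(a_\nu)$.
\end{proof}

Let $\phi$ be one of finitely many functions of the form $\rho_i$, $\sigma_j$, $Z_k'$, $Z_k''$ or $-\log\|s\|$ with $\|s\|\leq1$. We include in Lemma \ref{select} the corresponding negligible functions from Proposition \ref{taut}. Then $\phi\circ\gamma_\nu/A_\nu$ is bounded in $L^1_{\rm loc}$, and its Laplacian is at most $C\gamma_\nu^*\omega/A_\nu$. The Laplacians therefore have locally bounded mass. Passing to a subsequence, we obtain a limit
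$$[\phi]=\lim\phi\circ\gamma_\nu/A_\nu$$
in $W^{1,1}_{\rm loc}$, and we may assume that the functions and their gradients converge almost everywhere. The function $[\phi]$ is nonnegative and $\delta$-subharmonic, that is, locally a difference of subharmonic functions. We may also assume that, almost everywhere,
\begin{equation}\label{speed}
|\gamma_\nu'|=o(A_\nu),\qquad\log^+|\gamma_\nu'|_\cF=o(A_\nu).
\end{equation}
The first holds because $|\gamma_\nu'|=O(\sqrt{A_\nu})$ in $L^2_{\rm loc}$, and the second by Proposition \ref{taut}(2).

For a hermitian line bundle $M$, put $\mu_M=\lim\gamma_\nu^*\Theta_M/A_\nu$. The Poincar\'e--Lelong formula and Proposition \ref{taut} give, for a section $s$ of $M$,
\begin{equation}\label{limit}
\mu_{K_\cF}\leq0,\qquad\Delta[-\log\|s\|]\leq\mu_M,\qquad[-\log\|s\|]\leq C_s[\rho].
\end{equation}

\section{The conormal bundle}

On $\bC$ we identify real $1$-forms with vector fields so that $d^c\phi$ corresponds to $\nabla\phi$. Then $d$ corresponds to the divergence.

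\begin{proposition}\label{conormal}
There are constants $C_0$ and $c_j\geq2$, for $S_j\subset S''$, depending only on the model, with the following property. For every large $N$ there is a locally integrable vector field $b$ with $\mu_\cL\leq\dv b$ such that, almost everywhere:
\begin{enumerate}
\item where $[Z_N]=0$, we have $b=0$;
\item where $[Z_N']>0$, we have $|b|\leq C_0\sum|\nabla[\rho_i]|$, and $b=-\nabla[Z_N']$ if moreover $[Z_N']<N[\rho]$;
\item where $[Z_N'']>0$, we have $b=-\nabla E''$, with $E''=\min\big([Z_N''],\sum c_j[\sigma_j]\big)$.
\end{enumerate}
\end{proposition}

If $S''$ is empty, $b$ is a limit of $\gamma_\nu^*B/A_\nu$. Close to an irregular separatrix $B$ has poles of higher order, which we must first remove.

\subsection{The irregular separatrices}

Let $l_0\ll l\ll N$ be integers, the first two depending only on the model. Let $\cR$ be the part of a small neighbourhood of $S''$ where $Z_N\geq l\rho$. Use the coordinates from the proof of Lemma \ref{local}, with $k=N$, so that $|z|\lesssim|x|^l$ on $\cR$. Expanding a generator of $\cL$ in powers of $z$, we get
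\begin{equation}\label{expand}
\theta=x^a\upsilon\Big(dz+z\big(dh+\textstyle\sum\lambda_j\,d\log x_j+\eta_1\big)+x^{N-l_0}\eta_2\Big).
\end{equation}
Here $x^a=\prod x_j^{a_j}$. The unit $\upsilon$ and the coefficients of $\eta_1,\eta_2$ are holomorphic functions of the $x_j$ and of $z/x^{l_0}$. The forms $\eta_i$ have no $dz$ term, $\eta_2$ and $h$ are independent of $z$, and $x^ah$ is a holomorphic unit.

To see this, note that the coefficient of $dz$ in $\theta$ is $x^a$ times a unit, plus a multiple of $z$. After division by it, the term linear in $z$ agrees, modulo regular forms, with the restriction to $\hW$ of the closed form $\Omega-d\log\hat z$. Here $\Omega$ is scaled to have residue $1$ along $\hW$. Now apply Lemma \ref{closed}. This description also shows that $\lambda_j$ depends only on $S_j$, and that two choices of $h$ differ by a holomorphic function of the $x_j$ and $z/x^{l_0}$.

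For $l$ large, \eqref{expand} gives $d(z/x^{l_0})=O(|\cdot|)$ on the leaves in $\cR$. Consequently $2\,\partial\sigma_j=-d\log x_j+O(|\cdot|)$ there, and
\begin{equation}\label{beta}
\beta=d\log x^a-dh-\textstyle\sum\lambda_j\,d\log x_j+O(|\cdot|).
\end{equation}

Choose $\kappa$ such that $c_j:=\kappa a_j-\re\lambda_j\geq l+1$ for all $S_j\subset S''$, and then take $N$ large. Glue the local functions $h$ by a partition of unity into a function $h_0$, and define on $\cR$
$$\tilde h=h_0-i\sum\im\lambda_j\,\sigma_j,\qquad g=\im\tilde h,\qquad t=Z_N+\sum\re\lambda_j\,\sigma_j-\kappa\log|\tilde h|.$$
Then $\log|\tilde h|=\sum a_j\sigma_j+O(1)$ and $t=Z_N-\sum c_j\sigma_j+O(1)$. All the $a_j$ are positive by Lemma \ref{dichotomy}, so $\log|\tilde h|$ is comparable to $\rho$, and $|\cdot|_D\lesssim|\tilde h|\,|\cdot|$.

Consider the local $(1,0)$-form $\alpha=dh+i\sum\im\lambda_j\,d\log x_j$. We have
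\begin{equation}\label{dg}
dg=\im\alpha+O(|\cdot|),\qquad d\tilde h=\alpha+O(|\cdot|_D),\qquad\alpha/\tilde h=O(|\cdot|_D),
\end{equation}
and by \eqref{beta}
\begin{equation}\label{corrected}
B+dg=\sum(\re\lambda_j-a_j)\,d^c\sigma_j+O(|\cdot|).
\end{equation}
Where $t\leq\log|\tilde h|$, we have $Z_N\leq C\rho+O(1)$ with $C$ independent of $N$. There $|x^N/z|$ is bounded by a high power of $|x|$, and \eqref{expand} gives
\begin{equation}\label{dt}
dt=\re\big((1-\kappa/\tilde h)\,\alpha\big)+O(|\cdot|).
\end{equation}

Let $\chi$ be a smooth nondecreasing function, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. It satisfies $\chi'^2\leq C\chi$. For large $\tau$ put
$$\chi_0=\chi(\tau^{-1}\log|\tilde h|-1),\qquad\chi_1=\chi(t/\tau),\qquad B_\tau=B+\chi_1\,d(\chi_0g).$$
The correction vanishes near the boundary of $\cR$ in $Y\setminus D$, and we extend it by zero.

\begin{lemma}\label{btau}
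With $C$ independent of $\tau$, on curves tangent to $\cF$ in $Y\setminus D$ we have
\begin{gather}
|B_\tau|\leq C(|\cdot|_D+|\partial Z_N|)+e^{C\tau}|\cdot|,\label{dom}\\
dB_\tau\geq\Theta_\cL-\frac C\tau|\cdot|^2-\frac C{\tau^2}\mathbf 1_{\{\rho\leq C\tau\}}|\cdot|_D^2.\label{curv}
\end{gather}
\end{lemma}

\begin{proof}
Where $\rho\leq C\tau$, the last term of \eqref{dom} suffices. Elsewhere Lemma \ref{local} bounds $B$, except on the part of $\cR$ where $\chi_0=\chi_1=1$. Where $\chi_0=1$ we have $B_\tau=(1-\chi_1)B+\chi_1(B+dg)$, so \eqref{dom} follows from \eqref{corrected}.

We have $dB_\tau-\Theta_\cL=\tau^{-1}\chi'(t/\tau)\,dt\wedge d(\chi_0g)$. On the support of this form $t\leq\tau\leq\log|\tilde h|$, so \eqref{dt} applies. Writing $\chi_0'=\chi'(\tau^{-1}\log|\tilde h|-1)$, we have
$$dt\wedge d(\chi_0g)=\chi_0\,dt\wedge dg+\tau^{-1}\chi_0'\,g\,dt\wedge d\log|\tilde h|.$$
By \eqref{dg} and \eqref{dt}, $dt\wedge dg\geq\frac12|\alpha|^2-C|\cdot|^2$, and
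$$g\,dt\wedge d\log|\tilde h|=\frac{g^2}{|\tilde h|^2}\,\re\alpha\wedge\im\alpha+O\big(|\alpha|\,|\cdot|_D+|\cdot|_D^2\big).$$
The main term here is nonnegative. Since $\chi_0'^2\leq C\chi_0$, the mixed error term is absorbed by $\frac12\chi_0|\alpha|^2$, at the cost of $C\tau^{-2}|\cdot|_D^2$ on the support of $\chi_0'$. As $\rho\leq C\tau$ on that support, \eqref{curv} follows.
\end{proof}

\subsection{Proof of Proposition \ref{conormal}}

Take $\tau=\log\log A_\nu$ and $b_\nu=\gamma_\nu^*B_\tau/A_\nu$. By \eqref{dom}, $|b_\nu|$ is dominated by a sequence converging in $L^1_{\rm loc}$ to $C(\sum|\nabla[\rho_i]|+|\nabla[Z_N]|)$. So a subsequence has a weak limit $b$ in $L^1_{\rm loc}$, bounded by this function.

Integrating the Laplacian of the bounded function $e^{-\rho_i/\tau}\circ\gamma_\nu$ against a test function, we get on every compact set
$$\int e^{-\rho_i\circ\gamma_\nu/\tau}\,|\nabla(\rho_i\circ\gamma_\nu)|^2=O(\tau A_\nu).$$
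The error terms in \eqref{curv} thus have mass $O(A_\nu/\tau)$. At a point $w_0$ where $\gamma_\nu$ meets $D$ with multiplicity $d$, the form $\gamma_\nu^*B_\tau$ is bounded by $Cd/|w-w_0|+O(1)$. By Stokes' formula these points add an error of at most $C\gamma_\nu^*D$, which is $o(A_\nu)$. Hence $\mu_\cL\leq\dv b$.

To identify $b$, recall that two Sobolev functions have the same gradient almost everywhere on the set where they agree. In particular $b=0$ where $[\rho]=0$. Now let $w$ be a point with $[\rho](w)>0$ at which all the almost everywhere convergences hold. Then $\gamma_\nu(w)$ accumulates only on $D$. If $[Z_N]<N[\rho]$ at $w$, Lemma \ref{local}(2),(3) and \eqref{speed} give
\begin{equation}\label{first}
\gamma_\nu^*B/A_\nu\longrightarrow-\nabla[Z_N].
\end{equation}
If $[Z_N'']=0$ at $w$, the correction vanishes there for large $\nu$. Together with Lemma \ref{local}(1), this proves (1) and (2).

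Suppose that $[Z_N'']>0$ at $w$, and put $q=\sum c_j[\sigma_j]$, so that $q<N[\rho]$. If $[Z_N]<q$, the correction again vanishes and \eqref{first} applies. If $[Z_N]\geq q$, then for large $\nu$ the point $\gamma_\nu(w)$ lies in $\cR$ and $\chi_0=1$ there. By \eqref{beta}, $dh=O(|\cdot|_\cF)$, while $|h|\geq e^{cA_\nu}$ at these points. By \eqref{speed}, $d\log h(\gamma_\nu')$ tends to $0$, so $\sum a_j\nabla[\sigma_j]=0$. Hence \eqref{corrected} gives
\begin{equation}\label{second}
\gamma_\nu^*(B+dg)/A_\nu\longrightarrow-\nabla q.
\end{equation}
If $[Z_N]>q$, then $\chi_1=1$ for large $\nu$. On the set $[Z_N]=q$, the limits \eqref{first} and \eqref{second} agree almost everywhere, and $b_\nu$ is a convex combination of the two sequences. This proves (3).\qed

\section{Degeneracy and applications}

\subsection{Zariski dense mappings}

\begin{lemma}\label{test}
\begin{enumerate}
\item If $v\geq0$ is $\delta$-subharmonic on $\bC$, then $\nabla v/(1+v)\in L^2_{\rm loc}$.
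\item Let $V$ be a vector field with $\dv V\leq0$ and $|V|\leq\sum|\nabla v_j|$ for finitely many $\delta$-subharmonic functions $v_j$. If $\phi\geq0$ is a compactly supported $W^{1,2}$ function with $V\cdot\nabla\phi\in L^1$, then $\int V\cdot\nabla\phi\geq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), mollify $v$ and integrate $\Delta v$ against $\psi^2/(1+v)$, where $\psi$ is a test function.

For (2), the Riesz representation gives, locally, $\int_K|V|\leq C|K|^{1/2}$ for a measurable set $K$ of area $|K|$. By Lipschitz truncation \cite[\S6.6.3]{EG}, there are $C\lambda$-Lipschitz functions $\phi_\lambda\geq0$, supported in a fixed compact set, which agree with $\phi$ outside a set $K_\lambda$ of area $o(\lambda^{-2})$ as $\lambda\to\infty$. We have $\int V\cdot\nabla\phi_\lambda\geq0$, and the contribution of $K_\lambda$ tends to $0$.
\end{proof}

\begin{theorem}\label{dense}
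There is no mapping $f$ as in Section 3.
\end{theorem}

\begin{proof}
Since $K_Y$ is big, we may choose $H$ so that $K_Y+D\sim_\bQ2H+G$ with $G\geq D$. Choose the metrics compatibly, and let $C_1$ be such that $\Theta_{K_Y+D}$ and the $dd^c\rho_i$ are at most $C_1\omega$. Fix $\varepsilon\in(0,1)$, small in terms of $C_0$, $C_1$ and the number of components of $D$. Take $s,m,k$ as in Lemma \ref{siegel}, with $k\geq\sum c_j$. With $s_G$ the canonical section of the $\bQ$-divisor $G$, put
$$u=[-\log\|s_G\|]+\tfrac1m[-\log\|s\|].$$
By \eqref{limit},
$$[\rho]\leq u\leq C[\rho],\qquad[Z_k]\leq mu,\qquad\Delta u\leq\mu_\cL-\mu.$$
The constant $C$ depends only on $s$ and $G$. So we may fix a large $N>\max(k,mC)$ before passing to the limit. Let $b$ be given by Proposition \ref{conormal}, and put $V=\nabla u-b$. Then
$$\mu':=-\dv V\geq\mu,\qquad\Delta u\leq C_1\mu',\qquad\Delta[\rho_i]\leq C_1\mu'.$$
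We will show that $V=0$, which contradicts $\mu\neq0$.

\smallskip
\emph{First step: $V$ is almost a multiple of a gradient.} Put
$$E=\min([Z_N'],mu)+E'',\qquad u_1=\frac{u+E}{m+1},\qquad U=\{[Z_N']>mu\}.$$
At almost every point at most one of the two terms of $E$ is nonzero. Moreover $E''\leq\min([Z_N],k[\rho])=[Z_k]\leq mu$. Hence $u/(m+1)\leq u_1\leq u$.

Outside $U$, Proposition \ref{conormal} gives $b=-\nabla E$, that is, $V=(m+1)\nabla u_1$. On $U$ we have $u_1=u$, so $\nabla u_1=V+b$. In both cases
\begin{equation}\label{elliptic}
V\cdot\nabla u_1\geq\frac{|V|^2}{2(m+1)}-\frac12\mathbf 1_U|b|^2.
\end{equation}
On $U$ we have $[Z_k]\leq mu<[Z_N]$, so $[Z_k]=k[\rho]$ and $[\rho]\leq\varepsilon u$. Put $y_i=\min([\rho_i],\varepsilon u)$. Then $\Delta y_i\leq C_1\mu'$, because a minimum of superharmonic functions is superharmonic, and
\begin{equation}\label{bU}
|b|\leq C_0\sum|\nabla y_i|\quad\text{on }U.
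\end{equation}

\smallskip
\emph{Second step: the error is small.} Let $\psi$ be a test function. For $v$ equal to $u$, $u_1$ or $u+y_i/\varepsilon$, put
$$\Lambda(v)=\int V\cdot\nabla\frac{\psi^2}{1+v}.$$
These functions $v$ are comparable to $u$, and all the potentials whose gradients bound $V$ and $\nabla v$ are $O(u)$. So the integrals here and below converge by Lemma \ref{test}(1). By Lemma \ref{test}(2), $\Lambda(v)$ is nonnegative and decreases when $v$ increases.

Let $v=u$ or $v=u+y_i/\varepsilon$. Then $u\leq v\leq2u$ and $\dv(\nabla v+2C_1\varepsilon^{-1}V)\leq0$. Testing with $\psi^2/(1+v)$ and using the Cauchy--Schwarz inequality, we get
$$\int\frac{\psi^2|\nabla v|^2}{(1+v)^2}\leq\frac{4C_1}\varepsilon\Lambda(u)+4\int|\nabla\psi|^2.$$
Now $y_i$ is $\varepsilon$ times the difference of these two functions. So \eqref{bU} gives
$$\frac12\int_U\frac{\psi^2|b|^2}{(1+u)^2}\leq C_2\,\varepsilon\,\Lambda(u)+C_2\int|\nabla\psi|^2,$$
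where $C_2$ depends only on $C_0$, $C_1$ and the number of components of $D$. Our requirement on $\varepsilon$ is $C_2\varepsilon\leq1$.

\smallskip
\emph{Third step: parabolicity.} From \eqref{elliptic} and the last estimate,
$$\Lambda(u)\leq\Lambda(u_1)\leq-\frac1{4(m+1)}\int\frac{\psi^2|V|^2}{(1+u_1)^2}+\Lambda(u)+\big(4(m+1)+C_2\big)\int|\nabla\psi|^2.$$
On $\bC$ there are test functions equal to $1$ on any given compact set and with $\int|\nabla\psi|^2$ arbitrarily small. Hence $V=0$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem A]
If the distribution is defined by a twisted form $\theta$ with $\theta\wedge d\theta\not\equiv0$, then every germ of integral hypersurface lies in the zero set of $\theta\wedge d\theta$. So assume that it is a foliation.

Suppose that there is no rational first integral. By Theorems \ref{reduction} and \ref{dense}, $f$ is not Zariski dense. The Zariski closure of its image is then an invariant hypersurface, and there are finitely many of these by \cite{Jou}.

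Suppose that there is a rational first integral. On a birational model it defines a fibration over a curve, all but finitely many of whose fibres are smooth and of general type. Such fibres receive no meromorphic mapping of maximal rank from $\bC^{n-1}$, by \cite{KO}. So the image of $f$ lies in the image of the remaining fibres or of the exceptional locus.
\end{proof}

\begin{proof}[Proof of Corollary B]
The manifold $X$ is of general type by \cite{CP}. Let $P$ be a nonzero section of $S^m\Omega_X^1\otimes A^{-1}$. It vanishes on the derivative of every entire curve \cite[Corollary 7.9]{Dem}. Restricting $f$ to lines, we see that $P$ vanishes on the image of $df$.

Let $Z$ be the variety of pairs $(x,\Pi)$, where $\Pi\subset T_xX$ is a hyperplane on which $P_x$ vanishes. It is finite over the open set where $P_x\not\equiv0$, and $f$ lifts meromorphically to $Z$. Let $Z_i$ be resolutions of the components dominating $X$. Each $Z_i$ is of general type and carries the codimension one distribution obtained by pulling back $\Pi$. Unless the image of $f$ lies in a fixed proper algebraic subset, $f$ lifts to some $Z_i$ and is tangent to this distribution. We apply Theorem A to the $Z_i$ and project their exceptional sets to $X$.
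\end{proof}

\section{Existence of simple models}

We prove Theorem \ref{reduction}. We first show that, along every valuation, the foliation becomes a pull-back of a simple germ. This property survives further blow-ups, so Zariski's compactness argument gives one model on which it holds everywhere. We then resolve the separatrices.

\subsection{Elementary germs}

A germ is a \emph{corner} if it is simple and $\Sep$ converges. It is \emph{elementary} if it is a corner or is defined, in holomorphic coordinates $(x,z)$, by
\begin{equation}\label{bb}
\theta=dz+z\Big(d(x^{-a})+\sum_{i=1}^r\lambda_i\frac{dx_i}{x_i}\Big)+\sum_j\eta_j(x,z)\,dx_j,
\end{equation}
with $r\geq1$, $a\in\bN^r$, $\re\lambda_i>0$ and $\eta_j$ holomorphic.

\begin{lemma}\label{elementary}
Elementary germs are simple, and remain elementary at nearby points. If an elementary germ is not a corner, then $\Sep$ is a formal divisor along $x_1\cdots x_r=0$, and every convergent tangent arc through $0$ lies in $x_1\cdots x_r=0$. In both cases $\Sep$ also gives the separatrices at the nearby points of its support.
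\end{lemma}

\begin{proof}
For a corner, take a convergent logarithmic generator. Its residue along $x_i=0$ is a unit if $a_i>0$, and is $x^a$ times a unit otherwise. So Lemma \ref{simple}(3) applies at all nearby points of $\Sep$, and the germ is nonsingular elsewhere.

For \eqref{bb}, put $\xi=x_1\partial_{x_1}$. We look for a graph $z=\zeta(x)$ on which the restriction $b$ of $\theta$ satisfies $b(\xi)=0$, that is,
$$\xi\zeta+(\lambda_1-a_1x^{-a})\zeta+x_1\eta_1(x,\zeta)=0.$$
If some $a_i$ vanishes, we may assume $a_1=0$. This is then a Briot--Bouquet equation with parameters, and it has a holomorphic solution divisible by $x_1$. If all $a_i$ are positive, we solve it $x^a$-adically, with coefficients holomorphic on a fixed polydisc. Integrability gives
\begin{equation}\label{lie}
\Lie_\xi b=-(\lambda_1-a_1x^{-a}+x_1\partial_z\eta_1)\,b.
\end{equation}
Looking at the terms of lowest order in $x_1$, we get $b=0$ in both cases.

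Thus $\hat z=z-\zeta$ defines an invariant hypersurface, and
$$\theta/\hat z=d\log\hat z+d(x^{-a})+\textstyle\sum\lambda_i\,d\log x_i+(\text{a regular form}).$$
By Lemma \ref{simple}(3), the germ is simple at $0$ and at the nearby points of $x_1\cdots x_r=0$, with $\Sep=\{x_1\cdots x_r\hat z=0\}$. If $\zeta$ converges it is a corner. Otherwise the nearby germs are corners or are again of the form \eqref{bb}.

Finally, suppose that a convergent tangent arc $(\gamma(t),z(t))$ through $0$ is not contained in $x_1\cdots x_r=0$. Then $z(t)=\zeta(\gamma(t))$. For large $N$, the series $\zeta(\gamma(t)+t^Ny)$, with $y\in\bC^{n-1}$, satisfies a holomorphic first order system in $y$ with convergent initial value. So it converges. A formal series converges if its composition with a generically submersive holomorphic germ does \cite{EH}. Hence $\zeta$ converges.
\end{proof}

Say that $\cF$ has \emph{property \textup{(P)}} at a point if it is there the pull-back of an elementary germ by a generically submersive holomorphic mapping. This property is open, and is preserved by birational morphisms.

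\subsection{Three criteria}

A \emph{place} $P$ of $(X,\cF)$ consists of an irreducible subvariety $T\not\subset\Sing\cF$ and a valuation $w$ of $\bC(T)$ over $\bC$ with residue field $\bC$. The case $T\neq X$ is needed only for the induction. Let $\cO_P\subset\cO_{X,T}$ be the inverse image of the valuation ring. By Hironaka's theorem, $\cO_P$ is the union of the local rings at the centres of $w$ on the smooth projective models of $X$ which are unchanged at the generic point of $T$. Let $\cA_P$ be the union of the corresponding rings of holomorphic germs. We call $P$ \emph{good} if (P) holds at one of these centres.

\begin{proposition}\label{good}
Every place is good.
\end{proposition}

We argue by induction on $n$, the case $n=1$ being trivial. If $T=X$, let $v$ be the rank one coarsening of $w$, with absolute value $|\cdot|$ and valuation ring $\cO_v$. If $T\neq X$, put $\cO_v=\cO_{X,T}$. Let $(\cO,\fp)$ be the henselization of $\cO_v$, and let $L$ be its fraction field.

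The maximal ideal of $\cO_v$ is also an ideal of $\cO_P$, and $\cO_P+\fp$ is the henselization of $\cO_P$ along it. Since $\cA_P$ is henselian,
\begin{equation}\label{inclusion}
\cO_P+\fp\subset\cA_P.
\end{equation}
In particular, to prove (P) we may use models of finite extensions of $\bC(X)$ inside $L$. Every element of $\cO$ is sent into $\cO_P+\fp$ by multiplication by a suitable $c\in\cO_P\cap\cO^\times$. Hence forms $g_0\,dg_1\wedge\dots\wedge dg_j$, with $g_0\in\fp$ and $g_i\in\cO$, are holomorphic on sufficiently high models.

A \emph{chart} is a local subring $R\subset\cO$, with $\fm_R\subset\fp$, which is the henselization of a smooth variety at a not necessarily closed point, and whose fraction field contains $\bC(X)$. We use charts of subfields of $L$ in the same sense. An element of $\widehat R$ has a \emph{value at $P$}, which lies in the completion of $L$ if $T=X$, and in $\bC(T)$ otherwise. If $e\in R$ has nonzero value, then $\fm_R^N\subset e\fp$ for large $N$.

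\begin{lemma}\label{flow}
If a chart $R$ has a derivation $\xi$ tangent to $\cF$ and an element $y\in\fm_R$ with $\xi y$ a unit, then $P$ is good.
\end{lemma}

\begin{proof}
We may assume $\xi y=1$, and that everything is defined on a smooth affine variety with coordinate ring $\bC[t_1,\dots,t_q]\subset R$. Let $X'=\{y=0\}$. The formula $\pi^*g=\sum_j(-y)^j\xi^jg/j!$ defines the formal projection $\pi$ onto $X'$ along $\xi$. A local generator $\theta$ of $N_\cF^*$ is a unit times $\pi^*(\theta|_{X'})$. Taking values at $P$, we obtain a place $Q=\pi(P)$ of $X'$, which is good by induction. Let the local ring of a model with (P) at the centre of $Q$ be a localization of $\bC[g_1/e,\dots,g_l/e]$, where $e$ has nonzero value at $Q$. It suffices to show that $\pi^*g_i/\pi^*e\in\cA_P$.

Choose $c\in\cO_P\cap\cO^\times$ with all $ct_i\in\cO_P+\fp$. Regard $c$ as a parameter and use the coordinates $ct_i$. For large $M$, the field $c^M\xi$ is polynomial in these coordinates and in $c$, while $y/c^M\in\fp$. By Cauchy's existence theorem and \eqref{inclusion}, the flow of $\xi$ at time $-y$ converges. More precisely, let $g^{(N)}\in R$ be the sum of the first $N$ terms of $\pi^*g$. Then
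$$\pi^*g-g^{(N)}\in(y/c^M)^Nc^{-M'}\cA_P,$$
with $M'$ independent of $N$. For large $N$, this error lies in $e^{(N)}\fp\cA_P$, and $g_i^{(N)}/e^{(N)}\in\cO_P+\fp$. The assertion follows.
\end{proof}

We write $R_0\{z\}$ for the henselization of $R_0[z]$ at the ideal $(\fm_0,z)$, where $\fm_0=\fm_{R_0}$.

\begin{lemma}\label{separatrix}
Let $R=R_0\{z\}$ be a chart on which $\cF$ is defined by $\theta=dz-A$, with $A\in e^{-1}R\otimes\Omega^1_{R_0}$ and $0\neq e\in R_0$. Suppose that there is $\hat\zeta\in\widehat{\fm}_0$ such that $z=\hat\zeta$ is invariant and $z-\hat\zeta$ has value $0$ at $P$. Then $P$ is good.
\end{lemma}

\begin{proof}
Let $K_0$ be the fraction field of $R_0$. By integrability the form $-\partial_zA(\hat\zeta)$ is closed. Approximate it $\fm_0$-adically by $\beta\in e^{-1}\Omega^1_{R_0}$, so closely that the error and $d\beta$ have coefficients in $e^{-2}\widehat\fm_0^{N_0}$, where $\fm_0^{N_0}\subset e^2\fp$. Then $d\beta$ is holomorphic at the centre of $w$ on a high model of the base.

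Apply Lemma \ref{closed}, and blow up until $h$ is regular or is a unit divided by a monomial. In suitable holomorphic coordinates, $\beta$ is then $d(x^{-a})+\sum\lambda_i\,d\log x_i$ plus a holomorphic form. Choose $c\in K_0^\times$ vanishing at the centre and divisible by a high power of the equation of the polar divisor. On a model where $c$ is a monomial times a unit, $\beta+dc/c$ has the same shape, with all $\re\lambda_i>0$. This persists on higher models.

Take $\zeta\in\fm_0$ very close to $\hat\zeta$, so that $z'=(z-\zeta)/c\in\fp$. Taylor's formula gives
$$\frac\theta c=dz'+z'\Big(\beta+\frac{dc}c\Big)+\frac{d\zeta-A(\zeta)}c-z'\big(\partial_zA(\zeta)+\beta\big)-cz'^2A_2,$$
with $A_2\in e^{-1}R\otimes\Omega^1_{R_0}$. The third and fourth terms have coefficients in $\fp$, so they are holomorphic on a high model of the base. The last term is holomorphic in $z'$ and the coordinates of such a model, provided $c$ was chosen small enough. Indeed, for $T=X$ it suffices that $c\in e\fp$, and for $T\neq X$ we have $\zeta=0$ and $A_2$ is a fixed algebraic power series. So we have reached the form \eqref{bb}, and we conclude by \eqref{inclusion}.
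\end{proof}

These two lemmas settle the case $T\neq X$. Either some field tangent to $\cF$ is transverse to $T$, and Lemma \ref{flow} applies. Or $T$ is an invariant hypersurface, $\cO\simeq\bC(T)\{z\}$, and Lemma \ref{separatrix} applies with $\hat\zeta=0$. From now on $T=X$.

\begin{lemma}\label{logarithmic}
Let $R$ be a chart with regular parameters $t_1,\dots,t_r$, whose $v$-values are rationally independent, and possibly one more parameter $z$. Complete them to \'etale coordinates by units $u_i$. Suppose that $\cF$ is defined by
$$\theta=c\,dz+\sum b_j\,\frac{dt_j}{t_j}+\sum c_i\,du_i,$$
with coefficients in $R$, where some $b_j$ or $c_i$ is a unit. Then $P$ is good.
\end{lemma}

\begin{proof}
Suppose first that all $b_j$ lie in $\fm=\fm_R$, and normalize $c_1=1$. The tangent fields $\delta_j=t_j\partial_{t_j}-b_j\partial_{u_1}$ and $\delta=\sum\delta_j+z(\partial_z-c\,\partial_{u_1})$ commute, since their brackets are tangent to $\cF$ and proportional to $\partial_{u_1}$. With $b=\sum b_j+zc\in\fm$, this gives
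$$\delta b_1=\delta_1b\equiv-b_1\partial_{u_1}b\pmod{t_1}.$$
Now $\partial_{u_1}b\in\fm$, and $\delta$ acts as multiplication by $k$ on the $k$-th graded piece of $R/t_1$. Hence $t_1$ divides $b_1$, and Lemma \ref{flow} applies to $\delta_1/t_1$.

Otherwise normalize $b_1=1$ and put $\xi=t_1\partial_{t_1}$. Integrability gives $d\theta=\theta\wedge\Lie_\xi\theta$, which is $t_1$ times a logarithmic form. So $d\theta$ is logarithmic at the centre of $w$ on a high model. By Lemma \ref{closed}, on a higher model $\theta$ is $d(x^{-a})$ plus a logarithmic form. Put $\theta'=x^a\theta$, with residues $b_i'$. We claim that
\begin{equation}\label{residue}
\sum w(x_i)\otimes b_i'(0)\neq0
\end{equation}
in the value group tensored with $\bC$. Note that, for any valuation, such a residue does not depend on the model, as it sends $dg/g$ to the value of $g$. If $a\neq0$, the sum is $-w(x^a)\otimes1$. If $a=0$, the residue of $\theta$ for $v$ is $\sum v(t_j)\otimes\bar b_j$. It specializes to the image of the sum in \eqref{residue}, and this specialization is nonzero because $b_1=1$. This proves the claim.

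By Lemma \ref{simple}(3), $\theta'$ has a normal form \eqref{normal}, say with data $(a',\lambda')$. Choose integer linear forms $q$ cutting out the common kernel of $a'$ and $\lambda'$ over $\bQ$, with signs such that $w(x^q)\geq0$. Pass to a normal crossing model on which all the $x^q$ are regular. The orders of the $x^q$ along its components are nonnegative. So a vector $m$ violating \eqref{nonres} there is supported on components along which all $x^q$ have order $0$. Along these $\theta'$ has no pole, and we discard them. By \eqref{residue} some component remains, and we have a corner.
\end{proof}

\subsection{Proof of Proposition \ref{good}}

Choose in $\bC(X)$ a maximal family $(t_j)$ with rationally independent $v$-values, and a maximal family of $v$-units $(u_i)$ with algebraically independent residues. Let $d$ be the transcendence degree of $L$ over $\bC(t,u)$.

Consider a smooth model of a finite extension of $\bC(t,u)$ in $L$, on which the $u_i$ are regular and the $t_j$ are monomials times units. Counting dimensions, we see that the centre of $v$ is a stratum, that $v$ is monomial there, and that the $dt_j/t_j$ and $du_i$ form a basis of the logarithmic forms. If $d=0$, we divide $\theta$ by its largest coefficient in this basis and apply Lemma \ref{logarithmic}.

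For $d\geq1$ we use subfields of $L$ which contain $\bC(t,u)$ and are algebraically closed in $L$. They are henselian, and by Hensel's lemma they have the same residue field and value group as $L$. Let $K_0\subset K_1$ be two of them, with relative transcendence degree one, and let $z\in K_1\setminus K_0$. A \emph{disc coordinate} is an element $z'=(z-\zeta)/c\in\fp$ with $\zeta,c\in K_0$. We need the following classical fact:
\begin{equation}\label{disc}
\cO\cap K_1=\bigcup R_0\{z'\},
\end{equation}
a filtered union over the charts $R_0$ of $K_0$ and the disc coordinates $z'$.

To prove it, suppose that an element algebraic over $K_0$ lies in all the open discs $|z'|<1$. Then so do its conjugates, and so does their mean $\zeta_0\in K_0$. But the open disc of radius $|z-\zeta_0|$ about $z$ is one of these discs, a contradiction. Thus every nonzero polynomial in $z$ is a constant times a unit on a small disc. This describes the valuation ring of $K_0(z)$. In residue characteristic $0$, the immediate algebraic extension $K_1$ is the henselization of $K_0(z)$, and \eqref{disc} follows. In particular, every element of $K_1$ is an element of $K_0$ times a unit of some $R_0\{z'\}$.

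\smallskip
\emph{The case $d=1$.} Let $K_0$ be the algebraic closure of $\bC(t,u)$ in $L$, and let $K_1=L$. Write $\|\cdot\|$ for the maximum norm in the basis $dt_j/t_j,du_i$, so that $\|dc/c\|\leq1$ for $c\in K_0^\times$. If $\theta$ has no $dz$ term, Lemma \ref{logarithmic} applies. Otherwise write $\theta=dz-A$, and take $\epsilon\in K_0$ with $|\epsilon|^{-1}=\max(1,\|\partial_zA\|)$. This number is unchanged when $z$ is replaced by a disc coordinate. By \eqref{disc} we may assume that $\epsilon\,\partial_zA$ has coefficients in $R=R_0\{z\}$, and that $A$ has coefficients in $K_0R$.

In a disc coordinate $z'=(z-\zeta)/c$ with $|c|\leq1$, we have
$$\epsilon\theta/c=\epsilon\,dz'-\epsilon\,(A(\zeta)-d\zeta)/c+z'\eta,$$
where $\eta$ has coefficients in a chart. If the middle term has norm at least $1$, we divide by its largest coefficient and apply Lemma \ref{logarithmic}. So we may assume that
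\begin{equation}\label{small}
\|\epsilon\,(A(\zeta)-d\zeta)\|<|c|\qquad\text{whenever }|z-\zeta|<|c|\leq1.
\end{equation}
In particular, after enlarging $R_0$, the form $\epsilon A$ has coefficients in $R$.

Given $\zeta\in\fm_0$, choose $c\in K_0$ with $|z-\zeta-c|<|c|$. Applying \eqref{small} to $\zeta+c$, we get
$$\epsilon\,(A(\zeta)-d\zeta)/c\equiv\epsilon\,\big(dc/c-\partial_zA(0)\big)\pmod\fp.$$
Modulo $\fp$, the coefficients of the $dt_j/t_j$ in $dc/c$ are the rational coordinates of $v(c)$. Hence, except for at most one value of $v(c)$, the right side has a coefficient congruent to a unit of $R_0$. Then $c$ can be chosen in $R_0$, and we replace $\zeta$ by $\zeta+c$. If the exceptional value occurs, we enlarge $R_0$ once.

We obtain a sequence $\zeta_N\in\fm_0$ for which $v(z-\zeta_N)$ strictly increases in $v(R_0)$. Since $v$ is monomial on $R_0$, these values tend to infinity and $\zeta_N$ converges to some $\hat\zeta\in\widehat\fm_0$. By \eqref{small}, $z=\hat\zeta$ is invariant, and Lemma \ref{separatrix} applies.

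\smallskip
\emph{The case $d\geq2$.} Take subfields $K_{00}\subset K_0\subset L$ as above, of transcendence degrees $n-2$ and $n-1$. Choose $y\in K_0\setminus K_{00}$ and $z\in L\setminus K_0$. If $\theta$ has no $dz$ term, Lemma \ref{flow} applies to $\partial_{z'}$. Otherwise write $\theta=dz-A$. Put $a=A(\partial_y)$, where $\partial_y$ kills $K_{00}$, so that $\xi=\partial_y+a\partial_z$ is tangent to $\cF$.

Apply \eqref{disc} first to $z$ and then to $y$. The second change of coordinate only multiplies $a$ by an element of $K_{00}$. We obtain charts $R_0=R_{00}\{y\}$ and $R=R_0\{z\}$ such that $A$ has coefficients in $K_{00}R$ and
$$a=c_0\upsilon_0+c_1z\upsilon_1,\qquad c_0,c_1\in K_{00},\quad\upsilon_0\in R_0^\times,\quad\upsilon_1\in R^\times.$$
We enlarge $R_{00}$ as needed. If $|c_0|,|c_1|\leq1$, Lemma \ref{flow} applies to $\xi$ and $y$. If $|c_0|\geq\max(1,|c_1|)$, it applies to $\xi/a$ and $z$.

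In the remaining case, $\epsilon=1/c_1$ and $\epsilon c_0$ lie in $\fp$, and $\epsilon\,\partial_za$ is a unit. By Hensel's lemma we can solve $\epsilon a(\zeta_{N+1})=\epsilon\,\partial_y\zeta_N$ successively in $\fm_0$, starting from $\zeta_0=0$. The $\zeta_N$ converge $\epsilon$-adically to a solution $\hat\zeta$ of $\partial_y\zeta=a(\zeta)$. As in \eqref{lie}, the restriction $b$ of $\theta$ to $z=\hat\zeta$ is a unit times $\epsilon\Lie_{\partial_y}b$. Hence $b=0$.

If $z-\hat\zeta$ has value $0$ at $P$, Lemma \ref{separatrix} applies. Otherwise there is $c\in K_{00}$ such that $z'=(z-\zeta_N)/c-1\in\fp$ for large $N$. Then $\epsilon\xi z'$ is a unit of $R_0\{z'\}$ plus a multiple of $\epsilon^N/c$. For large $N$, Lemma \ref{flow} applies to $\epsilon\xi$ and $z'$.\qed

\subsection{Proof of Theorem \ref{reduction}}

The inverse limit of the smooth projective models of $X$, with their complex topologies, is compact. Its points are the places with $T=X$. By Proposition \ref{good} and the openness of (P), it is covered by finitely many open sets, each coming from an open set of some model on which (P) holds. On a model $X_1$ dominating these models and $X$, property (P) holds everywhere.

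Let $\Sigma\subset X_1$ be the singular set of $\cF$. Near $x\in\Sigma$, write $\cF$ as the pull-back of an elementary germ by $g$. Arcs in $\Sigma$ are tangent to $\cF$, so $g(\Sigma)\subset\Sep$. If $\Sep$ diverges, then $g(\Sigma)\subset\{x_1\cdots x_r=0\}$ by Lemma \ref{elementary}. In both cases the logarithmic generator $\theta_{\log}$ of the elementary germ can be pulled back to the formal completion along $\Sigma$ near $x$.

Let $\theta$ be a local generator of $N_\cF^*$, and define $\phi$ by $\theta=\phi\,g^*\theta_{\log}$. By \eqref{nonres}, $g^*\theta_{\log}$ has a simple pole with nonzero residue along each component of $g^{-1}(\Sep)$. By Lemma \ref{simple}(1), it vanishes along no other hypersurface. So at each point of $\Sigma$ near $x$, the function $\phi$ is a reduced equation of $g^{-1}(\Sep)$. This hypersurface is the union of the formal arcs through the point which are tangent to $\cF$, so it does not depend on $g$.

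The ideals $(\phi)+I_\Sigma^k$ therefore glue, and they are algebraic by GAGA. They define a reduced divisor $\hW_1\supset\Sigma$ in the formal completion of $X_1$ along $\Sigma$. The singular locus of $\hW_1$ is invariant and has codimension at least two in the ambient space, so it lies in $\Sigma$.

Blow up over $\Sigma$ until its inverse image is a simple normal crossing divisor. We now use Temkin's embedded desingularization \cite[Theorems 1.1.9 and 1.1.13]{Te}. It applies to a closed subscheme of a regular quasi-excellent formal scheme of characteristic $0$ with a simple normal crossing boundary. It makes the strict transform regular, with simple normal crossings with the total boundary, by blowing up regular centres lying over the locus where this fails.

Apply it to the strict transform of $\hW_1$. The centres lie over $\Sigma$, so they are algebraic. We obtain a projective manifold $Y$, a simple normal crossing divisor $D$ equal to the inverse image of $\Sigma$, and a smooth formal divisor $\hW$. The foliation is nonsingular outside $D$. At each point of $D$, the inverse image of $\Sep$ is the normal crossing divisor $D\cup\hW$. By Lemma \ref{simple}(2), $(Y,D,\hW)$ is a simple model.\qed

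\end{document}
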